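# Free Products Preserve Elementary Equivalence: A Short Proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Sela's theorem that the first order theory of a free product of groups is determined by the theories of its factors. The theorem is proved for arbitrary groups, and uniformly in the factors and in their number. We use Stallings graphs inside an ultraproduct, and no limit groups, Makanin–Razborov diagrams or quantifier elimination. The elementary equivalence of the non-abelian free groups follows from the same argument.

Feferman and Vaught [Fe-Va] showed that the theory of a direct product depends only on the theories of its factors, and Vaught asked whether this also holds for free products of groups. Sela gave a positive answer in [Se10].

**Theorem 5.4.** *If $A\equiv A'$ and $B\equiv B'$ are groups, then $A*B\equiv A'*B'$.*

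The proof in [Se10], the only earlier one we know, starts from the Makanin–Razborov diagrams of [Ja-Se]. It extends to free products the formal solutions, the bounds on rigid solutions and the sieve procedure that were developed for Tarski's problem. Here none of this theory is used.

We prove a uniform statement. Regard groups as structures with the relations $x=1$, $xy=1$ and $xy=z$, and call two groups *$m$-equivalent* if they satisfy the same sentences of quantifier rank at most $m$. There are finitely many $m$-equivalence classes, each defined by a sentence.

**Theorem 5.3.** *For every sentence $\Phi$ there is an integer $m$ with the following property. Suppose that, in each $m$-equivalence class, two families of groups either have the same number of members or both have at least $m$ members. Then $\Phi$ has the same truth value in their free products.*

This contains theorems 6.3, 7.1, 7.3 and 7.4 of [Se10]. We also obtain the next theorem, and with it the solution of Tarski's problem on elementary equivalence, due to Sela [Se6] and to Kharlampovich and Myasnikov [Kh-My].

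**Theorem 5.6.** *If $A$ is infinite, $B$ is non-trivial and $F$ is free, then $A*B$ is an elementary subgroup of $A*B*F$.*

The idea is to treat every non-trivial element of a factor as an independent letter. In an ultraproduct, a finite tuple then generates a subgroup whose graph has finitely many arcs, although the arcs may carry infinitely long words. We close this subgroup under cutting arcs and under identifying long overlaps (section 2). Every further element is obtained from the closure by adjoining free generators (section 3). These generators can be exchanged for new variables without changing the truth of a formula, so the closure is an elementary subgroup (section 4). For the empty tuple the closure consists of the words with finitely many distinct letters, and Vaught's question is easy for those (section 5).

Several ideas come from earlier work.

- The graphs are those of Stallings [St].
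- Replacing pieces of words by new variables goes back to Merzlyakov [Me].
- The scheme of a bounded closure followed by a generic extension is modelled on the zero-one law of Shelah and Spencer [Sh-Sp].
- Lemma 1.4 combines the fact that a dependent element does not raise the rank of a subgroup (see [Ro-Ve]) with a count familiar from systems of isometries with independent generators [Ga].
- Theorem 3.3 is related to Takahasi's theorem on algebraic extensions (see [Mi-Ve-We]), and it takes the place of the bounds of [Se3].
- Subgroups of ultrapowers defined by length conditions are tested for elementarity in [De].

We use only normal forms in free products and amalgams, Stallings graphs, the Hopf property of finitely generated virtually free groups, and textbook model theory [Ho]. We do not recover the quantifier elimination or the stability theorem of [Se10], nor its theorem 7.2 when both factors are finite.

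## §1. Words and Their Graphs

This section contains three lemmas on finite words and finite graphs.

Fix a family of groups $(A_i)$ and an infinite set $X$. Let $G=\ast_i A_i$ and $\Gamma=G*F(X)$. The non-trivial elements of the $A_i$ are called *constants*, the elements of $X^{\pm1}$ are called *variables*, and both are called *letters*. Sets of letters are always taken to be closed under inversion.

Let $\mathbb F$ be the group generated by the letters, subject only to the relations $a\cdot a^{-1}=1$. It is a free product of copies of $\mathbb Z$ and $\mathbb Z_2$, and its elements are reduced words. A letter *lies in* a subgroup if it is an element of it, and *occurs in* the subgroup if it appears in one of its words.

If $a,a'$ belong to the same factor and $a'\ne a^{-1}$, we write $[aa']$ for the constant that is their product. A reduced word is *normal* if no two adjacent letters belong to the same factor. Each $u\in\mathbb F$ has the same image in $\Gamma$ as a unique normal word $\bar u$. We identify $\Gamma$ with the set of normal words, and $\Gamma\models\varphi(u)$ means $\Gamma\models\varphi(\bar u)$. An automorphism of $\mathbb F$ that fixes the constants induces an automorphism of $\Gamma$.

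For $u,v\in H\le\mathbb F$ we write $u\sim_H v$ if $uv^{-1}$ is in the normal closure, in $H$, of those words $aa'[aa']^{-1}$ whose three letters lie in $H$.

Let $H\le\mathbb F$ be finitely generated. Its *graph* $\Delta(H)$ is the finite part of the Schreier graph of $H$ that is traced by the words of $H$, read from the base vertex. It is folded: at most one edge with a given label leaves a given vertex. A loop labelled by an involution is its own inverse, and we call it *self-inverse*.

A maximal tree in $\Delta(H)$ presents $H$ as a free product of cyclic groups, one for each remaining edge, of order two when the edge is self-inverse. The generators in any free decomposition into non-trivial cyclic groups are called a *basis*. The letters that lie in $H$ are the labels of the loops at the base, and they are part of a basis.

A vertex is *special* if it is the base, has at least three outgoing edges, or carries a self-inverse edge. A *block* is a non-trivial reduced path that joins special vertices and has no special vertex in its interior. By Euler characteristic, the number of blocks is bounded in terms of the number of generators of $H$. Up to inversion, each block is crossed by the loop of one of the generators. So if $H$ is generated by normal words, the labels of its blocks are normal.

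Let $H^\circ\ge H$ be generated by the labels of the blocks and the labels of the edges that leave special vertices. Let $H^+$ be generated by $H^\circ$ and the constants $[aa']$, where $a,a'$ are such edge labels or their inverses.

**Lemma 1.1.** *Let $u,v\in H$ be normal. Either the reduced word $uv$ is normal, or it has the form $u'aa'v'$, where $u',a,a',v'\in H^\circ$ and $\overline{uv}=u'[aa']v'$. In both cases $\overline{uv}\in H^+$ and $uv\sim_{H^+}\overline{uv}$.*

*Proof:* Write $u=u_1w$ and $v=w^{-1}v_1$ with $u_1v_1$ reduced. If this word is not normal, then $u_1=u'a$ and $v_1=a'v'$ with $a,a'$ in the same factor, and $u'[aa']v'$ is normal. The path $u_1$ ends at a special vertex. Indeed, it ends at the base if $w$ is empty. Otherwise $a^{-1}$, $a'$ and the first letter of $w$ label three distinct edges there. Hence $u_1,v_1,a,a'\in H^\circ$, and the lemma follows. ∎

**Definition 1.2.** Let $C\le\mathbb F$ be finitely generated. For each edge $e$ of $\Delta(C)$ that is not a loop at the base, up to inversion, choose a different variable $x_e$ that does not occur in $C$. Relabel $e$ by $x_e$, or by $x_eax_e^{-1}$ if $e$ is self-inverse with label $a$. The resulting homomorphism $s:C\to\mathbb F$ is a *generic relabelling* of $C$.

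The map $s$ fixes the letters that lie in $C$ and sends normal words to normal words. If $u\sim_Cv$, then $s(u)$ and $s(v)$ have the same image in $\Gamma$. Let $\rho$ be the endomorphism of $\mathbb F$ that sends each $x_e$ to the old label of $e$, or to $1$ if $e$ is self-inverse, and fixes the other letters. Then $\rho s$ is the identity of $C$.

Every involution $z\in\mathbb F$ is conjugate to a unique constant $a$. Given a variable $x$, we put $z^{(x)}=xax^{-1}$ in this case, and $z^{(x)}=x$ if $z$ has infinite order.

**Lemma 1.3.** *Let $C,Z\le\mathbb F$ be finitely generated, with $\langle C,Z\rangle=C*Z$, and suppose that every letter lying in $C*Z$ lies in $C$. Let $z_1,\dots,z_d$ be a basis of $Z$, and let $x_1,\dots,x_d\in X$ be distinct variables that do not occur in $C$. Define*
$$\theta:C*Z\to C*F(x_1,\dots,x_d),\qquad \theta|_C=\mathrm{id},\quad \theta(z_i)=z_i^{(x_i)}.$$
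*If $s$ and $s'$ are generic relabellings of these two groups, then $s=\alpha s'\theta$ for an automorphism $\alpha$ of $\mathbb F$ that fixes the constants.*

*Proof:* Let $H=\langle S\rangle*\langle h_1\rangle*\dots*\langle h_n\rangle$, where $S$ is the set of letters lying in $H$ and each $h_i\ne1$. Let $s$ be a generic relabelling of $H$. We claim that some automorphism $\alpha$, fixing $S$ and the constants, satisfies $\alpha s(h_i)=h_i^{(\xi_i)}$, where the $\xi_i$ are distinct variables outside $S$.

If the basis comes from a maximal tree, then $s(h_i)$ is $p\,x_e\,p'$ or $p\,x_eax_e^{-1}p^{-1}$, where $p,p'$ are words in the variables of the tree edges. The claim is then clear, with $\xi_i=x_e$.

For other bases, let $\mathbb F_0$ be generated by all the letters except these $\xi_i^{\pm1}$. Form a group $D$ from $\mathbb F_0*_{\langle S\rangle}H$ as follows. For each involution $h_i$, conjugate to the constant $a_i$, add a generator $t_i$ and the relation $t_ia_it_i^{-1}=h_i$. Then $D=\mathbb F_0*F_n$, where $F_n$ is freely generated by the $t_i$ and the $h_i$ of infinite order.

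The involutions $h_i$ represent the conjugacy classes of involutions of $H$ that miss $S$. So a change of basis only permutes the $t_i$ and multiplies them on the left by elements of $H$, and $D$ does not depend on the basis. The tree basis identifies $D$ with $\mathbb F$ in such a way that $H\to D$ becomes $\alpha s$. Any other basis gives another free complement of $\mathbb F_0$ with $n$ free generators. An automorphism that fixes $\mathbb F_0$ carries these generators to the $\xi_i$. This proves the claim.

Apply the claim to $C*Z$ and to $C*F(x_1,\dots,x_d)$, using the same basis of $C$. The two maps obtained on $C*Z$ differ by a permutation of $X$. ∎

We say that $H$ *synchronizes* a set of words $W$ *at length* $\ell$ if $pp'^{-1}\in H$ whenever $pw$ and $p'w$ are prefixes of words of $W^{\pm1}$ and $|w|=\ell$. When $W\subset H$, this means that all the occurrences of a given word of length $\ell$ trace the same path in $\Delta(H)$. The property persists when $H$ or $\ell$ is increased.

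**Lemma 1.4.** *If $L\le\mathbb F$ is generated by $r$ words of length at most $\ell$, where $\ell\ge1$, then some subgroup $L'\ge L$ with at most $4r+4$ generators synchronizes $L$ at length $\ell$.*

*Proof:* Add a letter $t$ to the generators of $L$, and put $n=r+1$. The words of even length form a free subgroup of $\mathbb F$. Its intersection $L_0$ with $L$ has rank at most $2n-1$. Let $\Pi$ be the set of products of an element of $L$ with a prefix of a generator. It contains every prefix of every word of $L$, and it meets at most $2n\ell$ right cosets of $L_0$.

Call $g=pp'^{-1}$ an *overlap* if $g$ has even length, and there is a reduced word of length $\ell$ whose prefixes $w_0,\dots,w_\ell$ all satisfy $pw_k,\,p'w_k\in\Pi$. As long as some overlap $g$ is not in $L_i$, put $L_{i+1}=\langle L_i,g\rangle$. Each step reduces the number of cosets that meet $\Pi$, so the process stops.

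Suppose that a step raises the rank. By the Hopf property, $L_{i+1}=L_i*\langle g\rangle$. Join the cosets $L_ip'w_k$ and $L_ipw_k$ by an edge, for $k=0,\dots,\ell$. A cycle among these edges would give a relation
$$h_qg^{\epsilon_q}\cdots h_1g^{\epsilon_1}=1,\qquad h_j\in L_i,\quad \epsilon_j=\pm1,$$
in which $h_j$ carries the end of one edge to the beginning of the next. If $\epsilon_{j+1}=-\epsilon_j$, then $h_j$ carries $pw_k$ to $pw_{k'}$, or $p'w_k$ to $p'w_{k'}$, with $k\ne k'$. So $h_j\ne1$, and the relation is impossible in $L_i*\langle g\rangle$. Hence the edges form a forest, and the step reduces the number of cosets by at least $\ell+1$.

The rank therefore rises at most $2n$ times, by one each time. Let $L'$ be generated by $t$ and the last $L_i$. It has at most $4n$ generators. If $pw$ and $p'w$ are prefixes of words of $L$ and $|w|=\ell$, then one of $pp'^{-1}$ and $(tp)p'^{-1}$ is an overlap. So $pp'^{-1}\in L'$. ∎

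## §2. Closed Chains

We now pass to an ultraproduct, and use lemma 1.4 to close a finite set of words under its own overlaps.

Fix a non-principal ultrafilter on $\mathbb N$. An *internal* object is a sequence of ordinary objects, taken modulo the ultrafilter, and *hyperfinite* means internally finite. The words *finite* and *infinite* keep their ordinary meaning. We use Łoś's theorem and *saturation*: a decreasing sequence of non-empty internal sets has non-empty intersection.

From now on $(A_i)$ is an internal family of groups and $X$ is the ultrapower of an infinite set. The groups $G,\Gamma,\mathbb F$ are formed internally, so they are ultraproducts of the groups of section 1, and words have hyperfinite length. Generated subgroups, free products and normal closures are also internal. Section 1 applies to all hyperfinitely generated subgroups.

A subgroup of $\mathbb F$ is *small* if it is generated by a finite set. If $H$ is small, then $\Delta(H)$ has finitely many blocks, and $H^\circ$ and $H^+$ are small.

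**Definition 2.1.** A *closed chain* is a sequence $\mathcal P=(P_j)_{j\in\mathbb N}$ of subgroups of $\mathbb F$, each generated by finitely many normal words, such that:

1. $P_j^\circ\le P_{j+1}$ for all $j$.
2. Let $W\subset P_j$ be internal and let $\ell$ be infinite. If $W$ is contained in a subgroup generated by finitely many words of length at most $\ell$, then some $P_{j'}$ synchronizes $W$ at length $\ell$.

A *stage* of $\mathcal P$ is a group $\langle P_j,T\rangle$, where $T$ is a finite set of letters that lie in no $P_i$. We write $E$ for the union of the stages, and $M(\mathcal P)$ for the set of normal words in $E$.

The stages form a directed family, and $E$ contains every letter. A small subgroup whose generators lie in $E$ is contained in a stage.

By (1), the graph of a stage $P=\langle P_j,T\rangle$ is $\Delta(P_j)$ with loops labelled by $T$ attached at the base. Hence $P=P_j*\langle T\rangle$, and $P^+$ is contained in a stage. By lemma 1.1, $M(\mathcal P)$ is a subgroup of $\Gamma$.

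**Lemma 2.2.** *Every finite set of normal words generates the first term of a closed chain in which no new letters occur.*

*Proof:* Given $P_0,\dots,P_j$, we let $P_{j+1}$ be generated by $P_j^\circ$ and the following finitely many words. Consider each triple $(i,\mathcal B,r)$, where $i,r\le j$ and $\mathcal B$ is a set of labels of blocks of $\Delta(P_i)$. Let $\ell_0\ge1$ be the least number, if there is one, such that $\mathcal B$ lies in a subgroup $L$ generated by $r$ words of length at most $\ell_0$. Take $L'$ from lemma 1.4. Add the labels of those blocks of $\Delta(L')$ that are crossed by the words of $\mathcal B$. These labels are subwords of words of $\mathcal B$, so they are normal and involve no new letters.

Let $W\subset P_i$ and $\ell$ be as in (2), and let $\mathcal B$ consist of the labels of the blocks of $\Delta(P_i)$ crossed by $W^{\pm1}$. A subword of a reduced product of words of length at most $\ell$ is a product of those words and two more such words. So $\mathcal B$ lies in a subgroup generated by a finite number $r$ of words of length at most $\ell$. The triple $(i,\mathcal B,r)$ is treated at some step $j$, with $\ell_0\le\ell$.

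Let $pw$ and $p'w$ be prefixes of words of $W^{\pm1}$, with $|w|=\ell$. In $\Delta(L')$ the paths $p$ and $p'$ end at the same vertex and continue along the same edge. Thus $p=p_1h$ and $p'=p_1'h$, where $h$ is an initial segment of the block containing that edge, and $p_1,p_1'$ are products of labels that we added. Hence $pp'^{-1}\in P_{j+1}$. ∎

**Proposition 2.3.** *Let $C$ be a hyperfinitely generated subgroup that contains every term of a closed chain $\mathcal P$, and let $s$ be a generic relabelling of $C$. Then $s\mathcal P=(s(P_j))$ is a closed chain. There is an isomorphism $M(\mathcal P)\to M(s\mathcal P)$ that agrees with $s$ on the normal words of every stage contained in $C$.*

*Proof:* By (1), the map $\Delta(P_j)\to\Delta(C)$ sends special vertices to the base, and sends the edges that leave them to loops at the base. Pull the relabelling back to $\Delta(P_j)$, subdividing the edges that receive three letters. The result is folded, so it is $\Delta(s(P_j))$. It has the same special vertices, and the same labels on the edges that leave them. A block with label $w$ now has label $s(w)$. Hence $s\mathcal P$ satisfies (1), and the same letters lie in $P_j$ and in $s(P_j)$.

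To check (2), let $W\subset s(P_j)$ be internal and contained in a subgroup generated by finitely many words of length at most $\ell$, with $\ell$ infinite. The same is true of $\rho(W)\subset P_j$. Cutting the generators into pieces, we may replace $\ell$ by $\lfloor\ell/3\rfloor$. So some $P_{j'}$, $j'\ge j$, synchronizes $\rho(W)$ at length $\lfloor\ell/3\rfloor$.

The map $\rho$ erases at most two consecutive letters of a word of $W$, and causes no cancellation. Thus two occurrences of a word of length $\ell$ in $W^{\pm1}$ give two occurrences of a word of length at least $\lfloor\ell/3\rfloor$ in $\rho(W)^{\pm1}$. These trace the same path in $\Delta(P_{j'})$. The original occurrences then share an edge of $\Delta(s(P_{j'}))$ at the same position. Since this graph is folded, they trace the same path.

The maps $s*\mathrm{id}:P_j*\langle T\rangle\to s(P_j)*\langle T\rangle$ combine to an isomorphism $\hat s$ between the unions of the stages, and $\hat s$ fixes every letter. The blocks on both sides are normal, and the labels at special vertices are unchanged. So $\hat s$ restricts to a bijection $M(\mathcal P)\to M(s\mathcal P)$. In the notation of lemma 1.1,
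$$\hat s(u'[aa']v')=\hat s(u')\,[aa']\,\hat s(v'),$$
which has the same image in $\Gamma$ as $\hat s(u)\hat s(v)$. So the bijection is a group isomorphism. Finally, $\hat s=s$ on the stages contained in $C$, because $s$ fixes the letters lying in $C$. ∎

## §3. Splittings over a Closed Chain

Fix a closed chain $\mathcal P$. In this section we show that every small subgroup generated by normal words lies in the free product of a stage and a complement, which remains free over all larger stages. The first lemma is where condition (2) is used.

**Lemma 3.1.** *Let $K$ be small. Let $W$ be an internal set of reduced paths between special vertices of $\Delta(K)$, closed under inversion, whose labels are normal and lie in some $P_j$. Then there are blocks $e_1,\dots,e_m$ and subpaths $\beta_1,\dots,\beta_m$ of paths of $W$, which join special vertices and have labels in $E$, such that:*

1. *$\beta_i$ crosses $e_i$ exactly once and does not cross $e_1,\dots,e_{i-1}$, counting crossings in both directions.*
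2. *$\beta_i=e_i$ if $e_i$ has finite length.*
3. *Every path of $W$ is a concatenation of the paths $\beta_i^{\pm1}$.*

*Proof:* We use induction on the finite number of blocks crossed by $W$. If they all have finite length, then their labels lie in $E$, and we take them all, with $\beta_i=e_i$.

Otherwise let $e$ be a longest one, of infinite length $\ell$. The labels of the paths of $W$ are products of the labels of the crossed blocks. So some $P_{j'}$, $j'\ge j$, synchronizes them at length $\ell$.

Follow each path of $W$ simultaneously in $\Delta(K)$ and, as a loop at the base, in $\Delta(P_{j'})$. Cut it at every moment when it is at a special vertex of *both* graphs. The pieces have labels in $P_{j'+1}$, and each crossing of $e$ lies within one piece.

Consider two crossings of $e$ in the positive direction. They trace the same path in both graphs. Continue both of them forward. At a moment when the vertex is not special in one of the graphs, neither path can end, and that graph forces the next letter. So the two paths agree, in both graphs, up to the next cut. The same holds backward. Hence all these crossings occupy the same position in copies of a single piece $\beta$, and $\beta$ crosses $e$ only once in the positive direction.

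If $\beta$ also crossed $e^{-1}$, then $\beta^{-1}$ would cross $e$, so $\beta^{-1}=\beta$ in both graphs. The middle edge of $\beta$ would be self-inverse in both graphs, and there would be cuts on both sides of it. Then $\beta$ would be a single edge, which is false.

Put $e_1=e$ and $\beta_1=\beta$. The pieces other than $\beta^{\pm1}$ do not cross $e$, and we apply the induction hypothesis to them. ∎

**Proposition 3.2.** *Let $K$ be a small subgroup that contains a stage $P$. Then $K=K_0*Z$, where $K_0$ and $Z$ are small and $P\le K_0\subset E$.*

*Suppose also that $K$ is generated by finitely many normal words. Then we may choose $Z$ with a basis $z_1,\dots,z_d$, a finite set $\Omega\subset K^\circ\cap E$ of normal words, and a finite $N$, so that the following holds. Every normal $y\in K$ is a hyperfinite product $g_1\cdots g_n$ of elements of $\Omega\cup\{z_i^{\pm1}\}$, in which every initial product $g_1\cdots g_k$ is a product of at most $N$ normal words of $K^\circ$.*

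*Proof:* Let $P=\langle P_j,T\rangle$. Apply lemma 3.1 to the loops in $\Delta(K)$ of the normal generators of $P_j$ and their inverses.

The blocks generate the groupoid of paths between special vertices, subject only to the relations $ee^{-1}=1$. For $i=1,\dots,m$ in turn, replace the generator $e_i$ by $\beta_i$. With a suitable orientation $\beta_i=u_ie_iv_i$, where $u_i,v_i$ involve only blocks other than $e_1,\dots,e_i$. So
$$e_i=u_i^{-1}\beta_iv_i^{-1} \tag{$*$}$$
is an invertible change of generators. It changes nothing when $e_i$ has finite length. We obtain a finite graph $\Theta$ on the special vertices, whose edges are the $\beta_i$ and the remaining blocks, and whose fundamental group is $K$.

Let $\Theta_0$ be the component of the base in the subgraph formed by the $\beta_i$ and the one-letter loops at the base. Its edge labels lie in $E$, and its fundamental group $K_0$ contains $P_j$ and $T$. Extend a maximal tree of $\Theta_0$ to a maximal tree of $\Theta$. This gives $K=K_0*Z$ and a basis $z_1,\dots,z_d$ of $Z$.

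Now suppose that $K$ is generated by finitely many normal words. Then all the edge labels of $\Theta$ are normal words of $K^\circ$. Write a normal $y\in K$ as a concatenation of blocks, and make the substitutions $(*)$ in turn, without cancelling.

After the $i$-th substitution, each initial segment of the new expression equals an initial segment of the previous expression multiplied by a subpath of $\beta_i^{\pm1}$. So we end with a path in $\Theta$ whose initial segments are each a product of a prefix of $y$ and at most $m$ such subpaths. All these factors are normal words of $K^\circ$.

Insert tree paths between consecutive edges of this path. This writes $y$ as a product of the $z_i^{\pm1}$ and of loops in $\Theta_0$ from a finite list. Write these loops out edge by edge, and let $\Omega$ be the set of edge labels of $\Theta_0$. Each initial product now differs from an initial segment of the path by a bounded number of edges of $\Theta$. ∎

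**Theorem 3.3.** *Let $Q$ be generated by finitely many normal words. For every sufficiently large stage $P$, the group $K=\langle P,Q\rangle$ splits as $P*Z$, with $Z$ as in the second part of proposition 3.2. Moreover, for every stage $P'\ge P$,*
$$\langle P',Z\rangle=P'*Z\qquad\text{and}\qquad (P'*Z)\cap E=P'.$$

*Proof:* A small subgroup $Y$ is a free product of $a$ copies of $\mathbb Z$ and $b$ copies of $\mathbb Z_2$. Put $\sigma(Y)=2a+b$. If a small subgroup $Y'$ is isomorphic to a quotient of $Y$, then abelianizing shows that neither $a$ nor $a+b$ increases. So $\sigma(Y')\le\sigma(Y)$, with equality only if $Y'\cong Y$.

Choose a small $Y$ with $\sigma(Y)$ minimal such that $Q\le\langle P,Y\rangle$ for some stage $P$. This inclusion holds for all larger stages as well. Fix any such $P$, and let $P'\ge P$ be a stage.

By proposition 3.2, $\langle P',Y\rangle=K_0*Y'$, where $K_0$ contains $P'$ and is contained in a stage. So $\sigma(Y')\ge\sigma(Y)$ by minimality. Killing $K_0$ shows that $Y'$ is a quotient of $Y$, and hence $Y'\cong Y$. By the Hopf property, the natural epimorphism $K_0*Y\to K_0*Y'$ is an isomorphism. In particular $\langle P',Y\rangle=P'*Y$.

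Since this holds for all stages $P'\ge P$, we have $(P'*Y)\cap E=P'$. Also $P'*Y=P'*_P(P*Y)$. Now $P\le K\le P*Y$, so $K\cap E=P$, and $\langle P',K\rangle=P'*_PK$ by the normal form in amalgams.

Apply proposition 3.2 to $K$. Necessarily $K_0=P$. Hence $K=P*Z$, and $\langle P',K\rangle=P'*Z\le P'*Y$. ∎

## §4. Elementary Subgroups

We now use the splitting of theorem 3.3 to move the witness of a formula into $M(\mathcal P)$.

**Theorem 4.1.** *For every closed chain $\mathcal P$, the group $M(\mathcal P)$ is an elementary subgroup of $\Gamma$.*

The proof is an induction on formulas, for all closed chains at once. Call a formula *absolute* if, for every closed chain $\mathcal P$, it has the same truth value in $M(\mathcal P)$ and in $\Gamma$ at every tuple from $M(\mathcal P)$. We need two lemmas.

**Lemma 4.2.** *Let $\varphi$ be absolute, and let $q$ be a tuple from $M(\mathcal P)$. There is a stage $P$ containing $q$ such that*
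$$\Gamma\models\varphi(q)\leftrightarrow\varphi(s(q))$$
*for every generic relabelling $s$ of every hyperfinitely generated $C\ge P$.*

*Proof:* Let $q$ lie in the stage $\langle P_{j_0},T\rangle$. Suppose that each $\langle P_j,T\rangle$, $j\ge j_0$, admits a counterexample $(C,s)$. By saturation there is a counterexample in which $C$ contains all of them. By proposition 2.3, $M(\mathcal P)\models\varphi(q)$ if and only if $M(s\mathcal P)\models\varphi(s(q))$. This contradicts the absoluteness of $\varphi$. ∎

For the second lemma, take $K=P*Z$ from theorem 3.3. By saturation, choose distinct $x_1,\dots,x_d\in X$ that occur neither in $K$ nor in any $P_j$. Define $\theta$ on each $P'*Z$ to be the identity on $P'$, with $\theta(z_i)=z_i^{(x_i)}$. The word $\theta(y)$ need not be normal when $y$ is, so we have to control its reduction.

**Lemma 4.3.** *Let $y\in K$ be normal, and put $\hat y=\overline{\theta(y)}$. Then $\hat y\in M(\mathcal P)$, and $\theta(y)\sim_{P'}\hat y$ for all sufficiently large stages $P'$.*

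*Proof:* Write $y=g_1\cdots g_n$ as in proposition 3.2. Each product $g_k\cdots g_l$ is a product of at most $2N$ normal words of $K^\circ$. Apply the operation $H\mapsto H^+$ to $K^\circ$, $2N$ times, to obtain $K'$. By lemma 1.1, $K'$ contains every $\overline{g_k\cdots g_l}$. It is generated by finitely many normal words, and no $x_i$ occurs in it. Theorem 3.3, applied to $K'$, gives a stage $R\ge P$ that contains $K'\cap E$. Let $P'$ be a stage containing $R^+$ and the $x_i$.

Starting from the sequence $g_1,\dots,g_n$, regard the $z_i^{\pm1}$ as formal symbols and call the other terms *word terms*. Make the following moves for as long as possible:

- replace two adjacent word terms $u,v$ by $\overline{uv}$;
- delete an empty word term;
- delete two adjacent symbols that are inverse to each other, where $z_i^{-1}=z_i$ if $z_i$ is an involution.

We claim that every word term always lies in $K'\cap R$. This holds at the start. Whatever has been deleted has trivial image in $\Gamma$, so each new word term $\overline{uv}$ equals some $\overline{g_k\cdots g_l}$, and lies in $K'$. If $u,v\in R$, it also lies in $R^+\subset E$ by lemma 1.1, and hence in $K'\cap E\subset R$. The claim is an internal statement, so it follows by internal induction on the number of moves.

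By lemma 1.1 again, no move changes the $\sim_{P'}$-class of the product of the $\theta$-images of the terms. When no move remains, these images concatenate to a normal word, because no $x_i$ occurs in a word term. This word is $\hat y$, and it lies in $P'$. ∎

*Proof of theorem 4.1:* Atomic formulas are absolute, and so are Boolean combinations of absolute formulas. Let $\varphi$ be absolute, let $q$ be a tuple from $M(\mathcal P)$, and suppose that $\Gamma\models\varphi(q,y)$ for some normal word $y$. It suffices to find $\hat y\in M(\mathcal P)$ with $\Gamma\models\varphi(q,\hat y)$.

By lemma 2.2, the tuple $(q,y)$ lies in the first term of some other closed chain. Lemma 4.2, for that chain, gives a subgroup $Q$ containing $(q,y)$ and generated by finitely many normal words, such that
$$\Gamma\models\varphi(s(q),s(y))\tag{$**$}$$
for every generic relabelling $s$ of a small subgroup containing $Q$.

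Apply theorem 3.3 to $\mathcal P$ and $Q$, with a stage $P$ that contains $q$. Define $\theta$ and $\hat y$ as above, so that $\theta(q)=q$. Choose a stage $P'\ge P$ that contains the $x_i$, and is large enough both for lemma 4.3 and for lemma 4.2 applied to $(q,\hat y)$.

No $x_i$ occurs in any $P_j$ or in $P$. So $P'=C*F(x_1,\dots,x_d)$, where $C\ge P$ is a stage in which no $x_i$ occurs. By theorem 3.3, $\langle C,Z\rangle=C*Z$. This group contains $Q$, and every letter lying in it lies in $C$.

Let $s$ and $s'$ be generic relabellings of $C*Z$ and of $P'$. By $(**)$ and lemma 1.3,
$$\Gamma\models\varphi(s'(q),s'\theta(y)).$$
By lemma 4.3, $s'\theta(y)$ and $s'(\hat y)$ have the same image in $\Gamma$. So $\Gamma\models\varphi(s'(q),s'(\hat y))$. By the choice of $P'$, we conclude that $\Gamma\models\varphi(q,\hat y)$. ∎

## §5. The Theory of a Free Product

We first show that the factors determine the theory of $\Gamma=G*F(X)$, and then remove $F(X)$. With a family of groups we associate the structure $\mathcal L$ on its set of constants, with the relations "$a,b$ belong to the same factor", "$b=a^{-1}$" and "$[ab]=c$".

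**Proposition 5.1.** *If two internal families satisfy $\mathcal L\equiv\mathcal L'$, then $\Gamma\equiv\Gamma'$.*

*Proof:* The chain $P_j=1$ is closed. So by theorem 4.1, the normal words with finitely many distinct letters form elementary subgroups $M_0\prec\Gamma$ and $M_0'\prec\Gamma'$.

Let $f$ be a partial elementary map from $\mathcal L$ to $\mathcal L'$ whose domain is finite and closed under inversion. Applying $f$ letter by letter, and fixing the variables, gives a partial bijection from $M_0$ to $M_0'$. It preserves the relation $\overline{uv}=w$ in both directions, since $\overline{uv}$ is computed by cancelling inverse letters and then merging at most one pair.

By saturation, $f$ can be extended to include any finite set of constants in its domain or in its range. So these partial bijections form a back-and-forth system, and $M_0\equiv M_0'$. ∎

**Proposition 5.2.** *If an internal family has at least two non-trivial factors and infinitely many constants, then $G\prec\Gamma$.*

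*Proof:* We use the Tarski–Vaught test. Let $q$ be a tuple from $G$, and suppose that $\Gamma\models\varphi(q,y)$. By lemma 2.2, $q$ lies in a closed chain in which no variable occurs. By theorem 4.1, we may then take $y$ to be a normal word of $H*F(x_1,\dots,x_m)$, where $m$ is finite and $H$ is a small subgroup, containing $q$, in which no variable occurs. It suffices to replace $y$ by a witness of the same kind with $m-1$ variables.

Put $x=x_m$ and $P=H*F(x_1,\dots,x_{m-1})$. The maximal subwords of $y$ without $x^{\pm1}$ lie in $P$. So their first and last letters belong to a finite set of letters $\Lambda$.

There is a constant $b$ with infinitely many constants outside its factor. Among those, choose $a,a'\notin\Lambda$ such that $a'\ne a^{-1}$, and such that $[aa']\notin\Lambda$ if this product is defined. Among them also choose an internal sequence $a_1,\dots,a_\nu$, with $\nu$ infinite, whose terms are distinct up to inversion. Let $\lambda$ exceed the number of edges of $\Delta(P)$, and set
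$$u=a\,b\,(a_1b)^\lambda(a_2b)^\lambda\cdots(a_\nu b)^\lambda\,a'.$$

Let $y_u$ be obtained from $y$ by substituting $u$ for $x$. Adjacent letters from the same factor appear in $y_u$ only at the ends of the copies of $u^{\pm1}$. They form runs of two or three letters, taken from a finite set. By the choice of $a$ and $a'$, every run has a non-trivial product. Replacing each run by its product therefore gives the normal word $\hat y=\overline{y_u}$.

Let $H'$ be generated by $H$, $u$, $a$, $a'$, the letters of the runs, and the products of consecutive letters within runs. Then $H'$ is small and no variable occurs in it. For $P'=H'*F(x_1,\dots,x_{m-1})$ we have $\hat y\in P'$ and $y_u\sim_{P'}\hat y$. It remains to show that $\Gamma\models\varphi(q,\hat y)$.

All formulas are now known to be absolute. By lemmas 2.2 and 4.2, there is a small $C\ge\langle P',x\rangle$ whose generic relabelling $s$ preserves the truth value of $\varphi$ at both $(q,y)$ and $(q,\hat y)$.

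Only finitely many letters label edges at special vertices of $\Delta(C)$, and $a,a'$ are among them. Choose $l$ so that $a_l^{\pm1}$ is not among them. In the loop that reads $u$, the subpath $(a_lb)^{\lambda-1}a_l$ meets no special vertex. So it lies inside one block, and crosses $\lambda$ distinct edges labelled $a_l$. One of these edges, $e$, is not in the image of $\Delta(P)$.

The letter $a_l^{\pm1}$ appears nowhere else in $u$. Hence $x_e$ occurs exactly once in $s(u)$, and does not occur in $s(P)$. The variable $x=s(x)$ occurs in neither. So the map $x\mapsto s(u)$, $x_e\mapsto x$, fixing the other letters, is an automorphism of $\mathbb F$. It carries $(s(q),s(y))$ to $(s(q),s(y_u))$. Finally, $s(y_u)$ and $s(\hat y)$ have the same image in $\Gamma$. Thus $\Gamma\models\varphi(s(q),s(\hat y))$, and so $\Gamma\models\varphi(q,\hat y)$. ∎

We now return to ordinary groups.

**Theorem 5.3.** *For every sentence $\Phi$ there is an integer $m$ with the following property. Suppose that, in each $m$-equivalence class, two families of groups either have the same number of members or both have at least $m$ members. Then $\Phi$ has the same truth value in their free products.*

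*Proof:* Two such families have structures $\mathcal L,\mathcal L'$ that agree on sentences of quantifier rank at most $m$. Indeed, in the Ehrenfeucht–Fraïssé game with $m$ rounds, the second player matches each newly visited factor with an unused $m$-equivalent factor, and follows a winning strategy in each matched pair.

Suppose that no $m$ works. For each $m$ choose a counterexample in which $\Phi$ holds in the first free product and fails in the second. These sequences define two internal families with $\mathcal L\equiv\mathcal L'$, $G\models\Phi$ and $G'\models\neg\Phi$.

If $\mathcal L$ is finite, then $\mathcal L\cong\mathcal L'$, so $G\cong G'$. If there is at most one non-trivial factor, then $G$ and $G'$ are obtained from $\mathcal L$ and $\mathcal L'$ by adjoining an identity element, so $G\equiv G'$. In all other cases, propositions 5.1 and 5.2 give $G\equiv\Gamma\equiv\Gamma'\equiv G'$. Each case is a contradiction. ∎

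**Theorem 5.4.** *If $A\equiv A'$ and $B\equiv B'$ are groups, then $A*B\equiv A'*B'$.*

*Proof:* The families $(A,B)$ and $(A',B')$ satisfy the hypothesis of theorem 5.3 for every $m$. ∎

**Corollary 5.5.** *Let $\Phi$ be a sentence.*

1. *For each $n$, the truth of $\Phi$ in $A_1*\dots*A_n$ is equivalent to a fixed Boolean combination of sentences about the individual factors.*
2. *There is an integer $k$ such that, for every group $H$, the truth value of $\Phi$ in the free product of $n$ copies of $H$ is the same for all $n\ge k$.*
3. *There is an integer $c$ such that, for every sequence of groups, the truth value of $\Phi$ changes at most $c$ times along $A_1,\ A_1*A_2,\ A_1*A_2*A_3,\dots$*

*Proof:* Take $m$ from theorem 5.3, and let $t$ be the number of $m$-equivalence classes. Each class is defined by a sentence, which gives (1). In (2) take $k=m$, and in (3) take $c=mt$. ∎

**Theorem 5.6.** *If $A$ is infinite, $B$ is non-trivial and $F$ is free, then $A*B$ is an elementary subgroup of $A*B*F$.*

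*Proof:* Let $F'$ be free of infinite rank. Apply proposition 5.2 to the ultrapowers of the families $(A,B)$ and $(A,B,F)$. By Łoś's theorem, both $A*B$ and $A*B*F$ are elementary subgroups of $A*B*F*F'$. Hence the first is elementary in the second. ∎

Taking $A=B=\mathbb Z$ shows that all non-abelian free groups are elementarily equivalent.
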